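\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\rank}{rank}

\title{Irreducibility of double ramification loci in arbitrary characteristic}
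\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper answers the question: \emph{Given integers $a_1,\dotsc,a_n$ with sum zero, what are the irreducible components of the locus in $\CM_{g,n}$ on which $\sum a_ip_i$ is principal?} Over any algebraically closed field, we show that the components are classified by the order of one torsion class, and we compute their multiplicities. No tameness is assumed. We deduce the classification of the components of double Hurwitz schemes in small characteristic, and an extension to all genera of Igusa's irreducibility theorem for modular curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Spaces of coverings of the projective line are among the oldest moduli spaces, and the first thing to ask about them is whether they are irreducible. Over $\mathbb C$, this is a question about orbits of the braid group. It was answered by Clebsch and Hurwitz for simple coverings, by Kluitmann \cite{Klu88} and Natanzon for coverings with one special fiber, and by Wajnryb \cite{Waj96} for two special fibers. In characteristic $p$, no such description of coverings is available. Fulton \cite{Ful69} showed by specialization that simple coverings of degree $d$ form an irreducible family if $p>d$. The case $p\le d$ remained open until the recent work of Christ, He, and Tyomkin \cite{CHT25}.

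We solve the corresponding problem for coverings with two arbitrary special fibers. Placing these fibers over $0$ and $\infty$, one prescribes the multiplicities of the zeros and poles of a rational function. The pointed curves admitting such a function form a \emph{double ramification locus}. In small characteristic, these loci behave differently than over $\mathbb C$. The general function in a component may be wildly ramified or inseparable, and a component in characteristic zero may break into several pieces modulo $p$. All of this is visible already for two points on a curve of genus one, where the components are modular curves and Igusa curves \cite{Igu68,KM85}. Recent related work in positive characteristic includes \cite{Hip26} on wildly ramified coverings and \cite{Str26} on strata of differentials.

\subsection{The main results}
Let $k$ be an algebraically closed field of characteristic $p\ge0$. Fix $g\ge1$ and a sequence $A=(a_1,\dotsc,a_n)$ of $n\ge 2$ non-zero integers with sum zero. Set
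\[
d:=\sum_{a_i>0}a_i\qquad\text{and}\qquad \delta:=\gcd(a_1,\dotsc,a_n).
\]
Let $\DR_g(A)\subset\CM_{g,n}$ be the closed substack on which $\CO_C(\sum a_ip_i)$ is trivial. For a positive divisor $r$ of $\delta$, let $Z_r\subseteq\DR_g(A)$ be the locus on which $\CO_C(\sum\frac{a_i}{\delta}p_i)$ has order exactly $r$. We write $m_p$ for the largest power of $p$ dividing $m$, and set $m_p:=1$ if $p=0$.

\begin{Thm}
For every positive divisor $r$ of $\delta$, the locus $Z_r$ is irreducible of dimension $2g-3+n$, unless $r=1$ and $n=2$, in which case it is empty. A general curve in $Z_r$ is ordinary. Furthermore, as cycles on $\CM_{g,n}$,
\[
[\DR_g(A)]=\sum_{r\mid\delta}\,(\delta/r)_p^{\,g}\cdot[\overline Z_r].
\]
\end{Thm}

For example, the two-pointed curves $(C,x,y)$ of genus $g$ for which $x-y$ has a given order $r\ge2$ form an irreducible family, whether or not $p$ divides $r$. For $g=1$, this is Igusa's theorem, which we use in the proof.

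The theorem has two applications. Theorem~\ref{thm:hurwitz} lists the components of the double Hurwitz schemes in every characteristic. When $p\ne2$ and both special fibers are unramified, it recovers the solution of Fulton's problem in \cite{CHT25}, which we do not use. To our knowledge, for two arbitrary fibers the answer was known only for $p=0$ and, by specialization, for $p>d$. Theorem~\ref{thm:reduction} describes the reduction modulo $p$ of each component in characteristic zero. We make no claim about three or more special fibers.

\subsection{The approach}
We show that the closure of every component of $\DR_g(A)$ contains one explicit family of chains of elliptic curves. This family depends only on $r$, and only one component passes through it.

To reach the family, we attach to each boundary point of the normalized component a flow on the dual graph. Point constraints on an auxiliary plane model produce a first boundary point at which the flow is non-degenerate. Near such a point, the component maps equidimensionally to a toric variety. This lets us contract edges and split vertices without leaving the component, and we transform the graph into a chain of $g$ bigons. Finally, we smooth the bigons to elliptic curves and equalize the orders of their torsion points.

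Several ingredients come from earlier work. Tropical point constraints go back to Mikhalkin \cite{Mik05}, and were applied in positive characteristic by Tyomkin \cite{Tyo13}. The moments of edges that we use to analyze them appear in \cite{Mik17}. Crossing walls at four-valent vertices, and using modular curves at vertices of genus one, are techniques of Christ, He, and Tyomkin \cite{CHT23}, \cite[\S4]{CHT22}. The monomial relations of Lemma~\ref{lem:type} underlie the compactifications of Holmes \cite{Hol21} and Marcus and Wise \cite{MW20}. The graphs in \S\ref{sec:chains} are those of \cite{CJM10}, and the last step resembles Boissy's treatment of handles in \cite{Boi15}.

\subsection{The structure of the paper}
Section~\ref{sec:notation} fixes notation and collects facts about torsion points. The local lifting statements are proved in \S\ref{sec:lift}, and the degeneration to a chain is constructed in \S\ref{sec:degeneration}. We prove the Main Theorem in \S\ref{sec:irr}. The applications occupy \S\ref{sec:hurwitz} and \S\ref{sec:reduction}.

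\section{Notation and terminology}\label{sec:notation}

\subsection{Flows}\label{sec:flows}
Let $\Gamma$ be a connected graph with vertices $V$, edges $E$, and some legs. An edge consists of two half-edges, and a leg of one. A \emph{flow} is a real function $w$ on the half-edges that takes opposite values on the two halves of each edge and sums to zero at each vertex. The \emph{weight} of an edge or leg is $|w(h)|$ for a half-edge $h$ in it. Edges of weight zero are called \emph{flat}. We orient the other edges and legs so that a half-edge with $w(h)>0$ points away from its vertex.

A \emph{cycle} is an integral flow vanishing on the legs. The cycles form a lattice, whose rank we denote by $b(\Gamma)$. For a cycle $\gamma$ and an edge $e$, the product $w_e\gamma_e:=w(h)\gamma(h)$ does not depend on the choice of the half $h$ of $e$. A function $\ell\colon E\to\RR$ is \emph{compatible} with $w$ if
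\begin{equation}\label{eq:compatible}
\sum_{e\in E}\ell_e\,w_e\gamma_e=0\quad\text{for all cycles }\gamma.
\end{equation}
Equivalently, there is $\nu\colon V\to\RR$ such that $\nu(v')-\nu(v)=\ell_ew(h)$ whenever $e$ joins $v$ to $v'$ and $h$ is its half at $v$.

Suppose that $\ell$ is positive. Then \emph{a compatible flow is determined by its values on the legs}, since the difference $u$ of two such flows satisfies $\sum\ell_eu_e^2=0$. Moreover, a compatible flow has no oriented circuits, since $\nu$ increases along oriented edges.

\subsection{Double ramification loci}
Let $B$ be a sequence of $n$ integers with sum zero. The Abel--Jacobi section $\CO_C(\sum b_ip_i)$ extends to a section $\sigma_B$ of the universal Jacobian over the moduli stack $\CM^\ct_{g,n}$ of curves of compact type. Its value on a component $C_v$ is $\CO(\sum_h w(h)p_h)$. Here $w$ is the unique flow on the dual tree with values $B$ on the legs, and $p_h$ is the point of $C_v$ corresponding to the half-edge $h$.

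By definition, $\DR_g(B)$ is the zero locus of $\sigma_B$ in $\CM_{g,n}$. It is locally given by $g$ equations, so its components have dimension at least $2g-3+n$. If $B\neq0$, then $\DR_1(B)$ is a proper closed substack of $\CM_{1,n}$.

\subsection{Types}
A \emph{type} is a pair $\Theta=(\Gamma,w)$, where $\Gamma$ is a stable graph of genus $g$ with $n$ legs, and $w$ is an integral flow with values $A$ on the legs that is compatible with some positive function $\ell$. Such a flow decomposes into $d$ oriented paths, so all its weights are at most $d$. Denote by $g_v$ and $n_v$ the genus and the valence of a vertex $v$, and by $w_v$ the sequence of values of $w$ at $v$. Set
\[
D_\Theta:=\prod_{v\in V}\DR_{g_v}(w_v)\subseteq\prod_{v\in V}\CM_{g_v,n_v}.
\]

A set $F\subseteq E$ is \emph{collapsible} if some compatible $\ell\ge0$ vanishes exactly on $F$. Contracting $F$ then gives a type $\Theta/F$. Any set of bridges and flat edges is collapsible. If there are no flat edges, then $F$ is collapsible whenever $\Gamma/F$ has no oriented circuits.

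\begin{defn}
A type is \emph{regular} if its flat edges contain no circuit, and every vertex satisfies either $g_v=0$, or $g_v=1$ and $w_v\ne0$. It is \emph{rational} if $g_v=0$ for all $v$.
\end{defn}

For a regular type, we have
\begin{equation}\label{eq:dim}
\dim D_\Theta\le\sum_{v\in V}(2g_v-3+n_v)=2g-3+n-\bigl(|E|-b(\Gamma)\bigr).
\end{equation}

\subsection{Valued fields}\label{sec:valued}
By a \emph{valued field} we mean an algebraically closed field $K\supseteq k$ with a real valuation trivial on $k$. Let $C$ be a smooth stable pointed curve over $K$, and $\Gamma$ the dual graph of its stable reduction. The \emph{length} of an edge $e$ is $\ell_e:=\val(t_e)$, where $xy=t_e$ is a local equation of the stable model at the node.

Let $f$ be a rational function whose divisor is supported on the marked points. For $v\in V$, choose $c\in K^\times$ such that $f/c$ reduces to a non-zero rational function $f_v$ on the normalized component $C_v$. Set $\nu_f(v):=\val(c)$, and let $w_f(h)$ be the order of $f_v$ at $p_h$. The \emph{slope formula}, see e.g.\ \cite[\S3.3]{CHT22}, states that $w_f$ is an integral flow, that its values on the legs are the orders of $f$, and that
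\[
\nu_f(v')-\nu_f(v)=\ell_e\,w_f(h)
\]
in the notation of \S\ref{sec:flows}. In particular, $w_f$ is compatible with $\ell$. If $f$ is invertible at a marked point $q$ whose leg is attached to $v$, then $\val f(q)=\nu_f(v)$.

\subsection{Torsion points}\label{sec:torsion}
In characteristic zero, we regard all abelian varieties as ordinary. Over a complete Noetherian local $k$-algebra with algebraically closed residue field, the formal group of an abelian scheme with ordinary closed fiber is a product of copies of $\widehat\GG_m$.

\begin{lem}\label{lem:order}
Consider an abelian scheme with ordinary closed fiber over a Noetherian local domain containing $k$. Then a torsion section has the same order at the closed point and at the generic point.
\end{lem}

\begin{proof}
We must show that a torsion section vanishing at the closed point is zero. We may pass to a complete discrete valuation ring $(R,\mathfrak m)$ with algebraically closed residue field that dominates the given ring. The section is then a torsion element of a power of $1+\mathfrak m$. This group is torsion free, since all roots of unity in $R$ belong to $k$.
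\end{proof}

Let $\CE\to\CM_{1,1}$ be the universal elliptic curve, and $I_s\subset\CE$ the locus of pairs $(E,P)$ such that $P$ has order exactly $s$. We use the following theorem of Igusa \cite{Igu68}; see also \cite[Corollary~12.6.2]{KM85}.

\begin{thm}\label{thm:igusa}
For every $s\ge1$, the locus $I_s$ is an irreducible curve dominating $\CM_{1,1}$.
\end{thm}

For $s=s_0p^j$ with $p\nmid s_0$ and $j>0$, the theorem is usually stated for the curve of triples $(E,P,Q)$, where $E$ is ordinary, $P$ has order $s_0$, and $Q$ generates the kernel of the iterated Verschiebung on $E^{(p^j)}$. That curve surjects onto $I_s$ via $(E^{(p^j)},P^{(p^j)}+Q)$.

The Tate curve gives two further properties of $I_s$.
\begin{enumerate}
\item[(T1)] \emph{The torsion scheme $\CE[s]$ is smooth over $k$ at a general point of $I_s$.} Indeed, the $s$-torsion of the Tate curve over $k((q))$ has the connected component $\Spec k((q))[x]/(x^s-q)$. It is reduced, and $x$ has order $s$. The map $\Spec k((q))\to\CM_{1,1}$ is flat, so $\CE[s]$ is generically reduced along $I_s$.
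\item[(T2)] \emph{If $s\ge2$, then $I_s\subset\CM_{1,2}$ has a point over a valued field whose dual graph consists of two vertices, each carrying one leg, joined by edges of lengths $1$ and $s-1$.} Indeed, take the points $1$ and $t$ on $K^\times/t^{s\ZZ}$, where $\val(t)=1$.
\end{enumerate}

\section{Local liftability results}\label{sec:lift}
From here to the end of \S\ref{sec:equalize}, we fix an irreducible component $Z$ of $\DR_g(A)$. We also fix a normal proper variety $Y$ with a finite surjective morphism to the closure of $Z$ in $\oM_{g,n}$. Points of $Y$ are geometric points, not necessarily closed.

\subsection{The type of a point}
Let $y$ be a point of $Y$, and $\CO_y$ the strict henselization of the local ring. Let $\Gamma$ be the dual graph of the curve over $y$, and $t_e\in\CO_y$ the smoothing parameters of its nodes. They are non-zero elements of the maximal ideal. The normalized components of the curve define the \emph{moduli point} of $y$ in $\prod_v\CM_{g_v,n_v}$.

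\begin{lem}\label{lem:type}
There is a unique integral flow $w$ on $\Gamma$ with values $A$ on the legs such that
\[
u_{w,\gamma}:=\prod_{e\in E}t_e^{\,w_e\gamma_e}
\]
is a unit in $\CO_y$ for every cycle $\gamma$. The pair $\Theta=(\Gamma,w)$ is a type, and the moduli point of $y$ belongs to $D_\Theta$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ has an edge. Over the fraction field of $\CO_y$, the curve is smooth and carries a function $f$ with divisor $\sum a_ip_i$. Consider a discrete valuation dominating $\CO_y$. By \S\ref{sec:flows} and \S\ref{sec:valued}, exactly one flow $w$ with values $A$ on the legs satisfies $\val(u_{w,\gamma})=0$ for all $\gamma$, namely $w_f$. It belongs to the finite set $\mathcal W$ of integral flows with values $A$ on the legs and weights at most $d$.

Let $X\to\Spec\CO_y$ be the closure of the graph of the rational functions $u_{w,\gamma}$ in a product of projective lines, where $w\in\mathcal W$ and $\gamma$ runs over a basis of cycles. Let $X_w\subseteq X$ be the open subset on which all the $u_{w,\gamma}$ are invertible. Every point of the closed fiber of $X$ is the center of a discrete valuation dominating $\CO_y$. Hence it belongs to exactly one $X_w$.

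Since $\CO_y$ is normal, the closed fiber is connected by Zariski's theorem. It is therefore contained in a single $X_w$, and $X=X_w$ by properness. Thus the $u_{w,\gamma}$ are units in $H^0(X,\CO_X)=\CO_y$. Uniqueness follows from the first paragraph. Finally, $w=w_f$ for any valuation as above, so the divisors $\sum_h w(h)p_h=\mathrm{div}(f_v)$ are principal.
\end{proof}

We call $\Theta$ the \emph{type of $y$}, and say that it \emph{occurs on $Y$}. If $y'$ is a generization of $y$ at which exactly the nodes in $F$ are smoothed, then $y'$ has type $\Theta/F$. This follows from uniqueness, because every cycle of $\Gamma/F$ lifts to $\Gamma$, and $t_e$ is a unit at $y'$ for $e\in F$.

\subsection{Contracting edges and splitting vertices}
We call a point of type $\Theta$ \emph{general} if its moduli point is the generic point of a component of $D_\Theta$.

\begin{prop}\label{prop:up}
Let $y$ be a point of regular type $\Theta$. Then $\dim Z=2g-3+n$, and the following hold:
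\begin{enumerate}
\item $y$ has a generization that is a general point of type $\Theta$;
\item for every collapsible set $F$, the point $y$ has a generization of type $\Theta/F$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a connected \'etale neighborhood $U$ of $y$ on which the $t_e$ are regular and the $u_{w,\gamma}$ are invertible. Let $U_0\subseteq U$ be the common zero set of the $t_e$. After shrinking $U$, we may identify the dual graphs of all curves over $U_0$ with $\Gamma$. By Lemma~\ref{lem:type}, all points of $U_0$ have type $\Theta$, and we get a morphism $U_0\to D_\Theta$. It has finite fibers, since $U\to\oM_{g,n}$ does.

Let $\Lambda\subseteq k(U)^\times/\CO(U)^\times$ be the subgroup generated by the classes $[t_e]$. It is free, as $U$ is normal. Each cycle $\gamma$ gives the relation $\sum w_e\gamma_e[t_e]=0$. This relation is non-trivial if $\gamma\ne0$, because the flat edges contain no circuit. Hence
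\[
\rho:=\rank\Lambda\le|E|-b(\Gamma).
\]
Let $P\subset\Lambda$ be the saturation of the monoid generated by the $[t_e]$. Choose a homomorphism $\Lambda\to k(U)^\times$ lifting the inclusion. By normality, it takes $P$ to $\CO(U)$. It therefore defines a morphism
\[
\varphi\colon U\to S:=\Spec k[P]
\]
to a normal toric variety of dimension $\rho$. Each $t_e$ is a unit times the pullback of the monomial $\chi_e$ corresponding to $[t_e]$. The common zero set of the $\chi_e$ is the single closed point $\varphi(y)$, and the fiber over it is $U_0$. Thus every component $T$ of $U_0$ satisfies
\[
\dim D_\Theta\ge\dim T\ge\dim Z-\rho\ge2g-3+n-\bigl(|E|-b(\Gamma)\bigr).
\]
By \eqref{eq:dim}, equality holds throughout. This gives the dimension of $Z$. It also shows that $T$ dominates a component of $D_\Theta$, which proves (1).

Since $U_0$ has pure dimension $\dim U-\dim S$, the morphism $\varphi$ is dominant, and it is equidimensional near $y$. An equidimensional morphism to a normal variety is open \cite[14.4.4]{EGA}, so generizations of $\varphi(y)$ lift to generizations of $y$. Since $\rho=|E|-b(\Gamma)$, the linear functionals on $\Lambda$ are exactly the functions $\ell$ compatible with $w$. Hence a collapsible set $F$ determines a face of $P$ containing $[t_e]$ precisely for $e\in F$. On the corresponding orbit of $S$, the monomial $\chi_e$ is invertible for $e\in F$ and vanishes otherwise. Lifting the generic point of this orbit proves (2).
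\end{proof}

\begin{prop}\label{prop:down}
Let $y$ be a general point of type $(\Gamma,w)$, and $W$ the corresponding component of $D_{(\Gamma,w)}$. Let $(C_v)_{v\in V}$ be a point of $W$ over a valued field $K$. Denote by $\Gamma_v$ the dual graph of the stable reduction of $C_v$. Then $Y$ has a point whose curve is obtained by gluing these reductions along $\Gamma$. Its flow agrees with $w$ on the edges of $\Gamma$, and on each $\Gamma_v$ it is the flow with values $w_v$ on the legs that is compatible with the edge lengths.
\end{prop}

\begin{proof}
Let $T$ be the closure in $Y\times_{\oM_{g,n}}\prod_v\oM_{g_v,n_v}$ of the point defined by $y$. By properness, $T$ surjects onto the closure of $W$. Lift $(C_v)$ to a $K$-point of $T$, and extend it to the valuation ring. Let $y'$ be the image in $Y$ of the closed point, and $w'$ its flow. The curve over $y'$ is the required one. Since $y$ is a generization of $y'$, the flow $w'$ agrees with $w$ on the edges of $\Gamma$. If $\gamma$ is a cycle of $\Gamma_v$, then $u_{w',\gamma}$ pulls back to a unit of the valuation ring. Its valuation is the left side of \eqref{eq:compatible} for $\Gamma_v$, which therefore vanishes.
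\end{proof}

\section{Degeneration to chains}\label{sec:degeneration}

\subsection{Point constraints}
We first find a point to which the results of \S\ref{sec:lift} apply.

\begin{prop}\label{prop:corner}
Some regular rational type occurs on $Y$.
\end{prop}

\begin{proof}
\textbf{Step 1. An auxiliary plane model.} Fix a prime number $N>\max\{d,2g\}$. Consider triples $(C,f,x)$, where $C$ is a pointed curve in $Z$, the function $f$ has divisor $\sum a_ip_i$, and the function $x$ has degree $N$. The choice of $f$ depends on one parameter. The polar divisor of $x$ depends on $N$ parameters, and $x$ on $N+1-g$ more. Thus the triples form a family of dimension at least
\[
M:=n+2N+g-1.
\]
The map $(x,f)\colon C\to\PP^1\times\PP^1$ is birational onto its image, because its degree divides both $N$ and $d$. Hence the image determines the triple up to finitely many choices, and the images contain an $M$-dimensional locally closed subvariety $T$ of a linear system.

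Passing through a point is a hyperplane condition, and no given curve satisfies it for a general point. So $M$ general such hyperplanes meet $\overline T$ and miss $\overline T\setminus T$. In other words, a curve of the family passes through $M$ general points.

Let $K$ be the algebraic closure of the purely transcendental field $k(\xi_1,\eta_1,\dotsc,\xi_M,\eta_M)$. Choose a valuation for which the $2M$ numbers $\val(\xi_j),\val(\eta_j)$ are linearly independent over $\QQ$. We obtain a triple $(C,f,x)$ over $K$ and points $q_j\in C$ with $x(q_j)=\xi_j$ and $f(q_j)=\eta_j$.

\textbf{Step 2. The flow of moments.} Mark on $C$ the points $q_j$ and the zeros and poles of $x$ and $f$. Let $\Gamma'$ be the dual graph of the stable reduction. For a half-edge $h$ at a vertex $v$, set
\[
\nu(v):=(\nu_x(v),\nu_f(v)),\qquad \omega(h):=(w_x(h),w_f(h)),\qquad \phi(h):=\det\bigl(\nu(v),\omega(h)\bigr).
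\]
By the slope formula, $\phi$ is a real flow vanishing on the legs of the $q_j$. Let $\mathcal F$ be the $\QQ$-vector space of rational flows vanishing on these legs. There are at most $n+2N$ other legs, so
\[
\dim\mathcal F\le n+2N-1+b(\Gamma')\le M.
\]

The leg of $q_j$ is attached to a vertex $v_j$ with $\nu(v_j)=(\val\xi_j,\val\eta_j)$. Walking from $v_j$ along edges with $\omega=0$, we reach a vertex with the same value of $\nu$ and with a half-edge $h_j$ such that $\omega(h_j)\ne0$. Then $\phi(h_j)$ is a non-trivial integral combination of $\val(\xi_j)$ and $\val(\eta_j)$. Hence the $M$ numbers $\phi(h_j)$ are linearly independent over $\QQ$.

It follows that $\dim\mathcal F=M$, that $b(\Gamma')=g$, and that the coordinates of $\phi$ in a basis of $\mathcal F$ are linearly independent over $\QQ$. Thus \emph{every rational linear relation among the values of $\phi$ holds for all flows in $\mathcal F$}.

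\textbf{Step 3. There are no flat circuits.} Suppose that $w_f$ vanishes on a circuit of $\Gamma'$. Orient the circuit, and let $\gamma\in\mathcal F$ be the corresponding cycle. The function $\nu_f$ takes a constant value $c$ on the circuit, so $\phi(h)=-c\,w_x(h)$ there. Therefore
\[
w_x(h')\phi(h)=w_x(h)\phi(h')
\]
for any two half-edges with $\gamma(h)=\gamma(h')=1$. This relation must hold with $\gamma$ in place of $\phi$, so $w_x$ is constant along the oriented circuit. The constant is zero by \eqref{eq:compatible}. But then $\phi(h)=0$, and this relation fails for $\gamma$. We have reached a contradiction.

Finally, lift the $n$-pointed curve $C$ to a $K$-point of $Y$, and let $(\Gamma,w)$ be the type of its specialization. The graph $\Gamma$ is obtained from $\Gamma'$ by forgetting the extra legs and stabilizing, so $b(\Gamma)=g$. The flow $w$ is compatible with the edge lengths, and hence equals $w_f$. Each edge of $\Gamma$ corresponds to a path in $\Gamma'$ on which $w_f$ is constant. Thus the flat edges of $\Gamma$ contain no circuit.
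\end{proof}

\subsection{Chains}\label{sec:chains}
A \emph{bigon} consists of two trivalent vertices of genus zero joined by two equally oriented edges of positive weights $c$ and $d-c$. A \emph{link} is either a bigon or a bivalent vertex of genus one. In the latter case we call it \emph{elliptic}.

\begin{defn}
A \emph{chain type} consists of a tree carrying the incoming legs, followed by $g$ links, followed by a tree carrying the outgoing legs. The vertices of the trees have genus zero, and consecutive pieces are joined by bridges of weight $d$. If there is only one incoming or only one outgoing leg, then the corresponding tree is omitted and the leg is attached to the link.
\end{defn}

Chain types have no flat edges, and hence are regular.

\begin{prop}\label{prop:chain}
Some chain type, all of whose links are bigons, occurs on $Y$.
\end{prop}

\begin{proof}
Let $\Theta$ be a regular rational type occurring on $Y$. Let $F$ be a collapsible subtree, possibly without edges, such that $\Theta/F$ is regular. By Proposition~\ref{prop:up}, there is a general point of type $\Theta/F$. Since $D_{\Theta/F}=\prod_v\CM_{0,n_v}$, Proposition~\ref{prop:down} allows us to replace the vertices of $\Theta/F$ by arbitrary stable trees. The result is again a regular rational type occurring on $Y$. We call this operation a \emph{move}. Starting from Proposition~\ref{prop:corner}, we may thus assume that $\Theta$ is trivalent.

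\textbf{Step 1. Removing flat edges.} If there are flat edges, then one of them has an endpoint at which $w$ does not vanish identically. It is not a loop. Contracting it preserves regularity, and gives a vertex with values $c,-c,c',-c'$, where $c>0$ and $c'\ge0$. Split this vertex by grouping $c$ with $c'$. This move decreases the number of flat edges, so we may assume that there are none. Every vertex is now a \emph{join}, with two incoming half-edges, or a \emph{cut}, with two outgoing ones. The moves below create no flat edges.

\textbf{Step 2. Joining entries.} Call a connected subgraph $G$ \emph{final} if it contains every oriented path starting at one of its vertices. Its \emph{entries} are the edges and legs pointing into it from outside. We claim that, after moves inside $G$, the entries are merged by a tree of joins into a single edge or leg.

Suppose that $G$ has at least two entries. By connectedness, some vertex can be reached by oriented paths from two different entries. Let $v$ be such a vertex that is minimal with respect to the orientation. Then $v$ is a join, each of its two incoming edges can be reached from exactly one entry, and these two entries are different. Here an entry is regarded as reachable from itself.

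Suppose that one of the two incoming edges is not an entry, and let $v'$ be its tail. This edge is the only oriented path from $v'$ to $v$, so it is collapsible. Contract it. Then split the resulting vertex by grouping an incoming half-edge of $v'$ with the other incoming half-edge of $v$. The new join has the properties of $v$ listed above, and fewer ancestors in $G$.

Repeating this, we arrive at a join of two entries. Removing it from $G$ leaves either nothing, or a final subgraph with fewer entries. The claim follows by induction.

\textbf{Step 3. Splitting off bigons.} Apply Step 2 to the whole graph. This produces the first tree of the chain, followed by a final subgraph $G$ with a single entry, of weight $d$, and with $b(G)=g$.

Suppose that $b(G)>0$. The vertex at the entry is a cut. Let $F$ be the tree spanned by the cuts that can be reached from the entry through cuts only. It is collapsible. Since $b(G)>0$, the subgraph $G$ contains a join. The incoming edges $e_1,e_2$ of a minimal join both start in $F$. By a move, rearrange $F$ so that $e_1$ starts at the vertex $v$ at the entry.

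Then $G\setminus v$ is connected, since both edges leaving $v$ lead to this join. It is final and has two entries. By Step 2, we may assume that they meet at a join, and thus form a bigon. What follows the bigon is a leg, or a final subgraph with a single entry and first Betti number $b(G)-1$. After $g$ repetitions we obtain the required type.
\end{proof}

\section{Irreducibility of double ramification loci}\label{sec:irr}

\subsection{The orders of elliptic links}\label{sec:equalize}
Let $y$ be a point of chain type. An elliptic link corresponds to a curve of genus one with two distinct special points. Their difference has order $s\ge2$ dividing $d$, which we call the \emph{order} of the link. We say that $y$ is \emph{ordinary} if all these curves are ordinary. General points are ordinary, because every component of $\DR_1(d,-d)$ dominates $\CM_{1,1}$.

By Lemma~\ref{lem:order}, an ordinary elliptic link keeps its order under any generization that does not smooth its nodes. When applying Proposition~\ref{prop:down}, we take general constant curves at all vertices that we do not mention. Thus links that are not involved in a step below remain ordinary and keep their orders.

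\begin{lem}\label{lem:bigon}
Let $y$ be a point of chain type having a bigon with weights $c$ and $d-c$. Then $y$ has a general generization at which exactly the two nodes of the bigon are smoothed. The order of the new link is divisible by $d/\gcd(c,d)$.
\end{lem}

\begin{proof}
The two edges of a bigon form a collapsible set, so the generization $y'$ exists by Proposition~\ref{prop:up}. Let $s$ be the order of the new link. Choose a discrete valuation centered at $y$ on the closure of $y'$ in $\Spec\CO_y$. The link degenerates to the bigon. By the slope formula, the bigon carries an integral flow with values $\pm s$ on its two outer half-edges that is compatible with the edge lengths. By Lemma~\ref{lem:type} and \S\ref{sec:flows}, this flow is $\frac sd w$. Hence $d$ divides $sc$.
\end{proof}

\begin{lem}\label{lem:lcm}
Let $y$ be an ordinary point of chain type. Suppose that an elliptic link of order $s$ is joined by a bridge to a trivalent vertex of genus zero, whose other two half-edges have weights $c$ and $d-c$. Set $s_0:=d/\gcd(c,d)$. Then there is an ordinary point of the same type at which this link has order $\lcm(s,s_0)$, and the other elliptic links have the same orders as at $y$.
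\end{lem}

\begin{proof}
By Proposition~\ref{prop:up}, there is a general generization $y'$ of $y$ at which exactly this bridge is smoothed. Its type has a trivalent vertex $v$ of genus one, with
\[
w_v=\pm\gcd(c,d)\cdot B,\qquad B=(-s_0,b_1,b_2),
\]
where $b_1,b_2$ are coprime positive integers with sum $s_0$. Taking the first point as the origin, write the corresponding curve as $(E,P_1,P_2)$. Then $\sigma_B=b_1P_1+b_2P_2$ is a torsion point. At $y$, it specializes to $s_0$ times the difference of the special points of the link. By Lemma~\ref{lem:order}, its order is $m:=s/\gcd(s,s_0)$.

Let $S\subset\CE\times_{\CM_{1,1}}\CE$ be the locus on which $b_1P_1+b_2P_2$ has order $m$. Since $\gcd(b_1,b_2)=1$, an element of $\mathrm{GL}_2(\ZZ)$ identifies $S$ with $I_m\times_{\CM_{1,1}}\CE$. So $S$ is an irreducible surface by Theorem~\ref{thm:igusa}. As $y'$ is general, $(E,P_1,P_2)$ is its generic point.

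Let $E'$ be an ordinary elliptic curve over $k$, with a point $P'$ of order $\lcm(s,s_0)$. Then $s_0P'$ has order $m$, and $(E',P',P')\in S$. Choose a real valuation of the function field of $S$ centered at this point. The stable reduction of $(E,P_1,P_2)$ is $E'$, with a rational tail at $P'$ carrying the last two marked points. Now apply Proposition~\ref{prop:down}.
\end{proof}

Let $\Theta_0$ be the chain type in which all links are elliptic and each of the two trees has at most one vertex. For a divisor $s\ge2$ of $d$, let $\Sigma_s\subset\CM^\ct_{g,n}$ be the locus of curves with the dual graph of $\Theta_0$, all of whose links have order $s$. It is the image of the product of $g$ copies of $I_s$ and at most two moduli spaces of pointed rational curves. Hence it is irreducible.

The value of $\sigma_{A/\delta}$ on each link is $\pm d/\delta$ times the difference of the special points. So if $d/\delta$ divides $s$, then
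\begin{equation}\label{eq:order}
\sigma_{A/\delta}\ \text{ has order }\ s\delta/d\ \text{ along }\ \Sigma_s.
\end{equation}

\begin{thm}\label{thm:degeneration}
Let $r$ be the order of $\sigma_{A/\delta}$ at the generic point of $Z$, and set $s:=rd/\delta$. Then $s\ge2$, and the closure of $Z$ contains $\Sigma_s$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:chain} and~\ref{prop:up}, there are general points of type $\Theta_0$. Among them, choose one for which the product of the orders $s_1,\dotsc,s_g$ of the links is maximal.

Consider two adjacent links, numbered $i$ and $j$. By (T2) and Proposition~\ref{prop:down}, we can degenerate the $j$-th link to a bigon with edge lengths $1$ and $s_j-1$. Its weights are then $d-d/s_j$ and $d/s_j$. Lemma~\ref{lem:lcm} replaces $s_i$ by $\lcm(s_i,s_j)$. Lemma~\ref{lem:bigon} then turns the bigon back into an elliptic link, whose order is a multiple of $s_j$. By maximality, $s_j$ divides $s_i$. Exchanging $i$ and $j$, we conclude that all links have the same order $s'\ge2$.

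Next, we claim that $d/\gcd(a_i,d)$ divides $s'$ for every $i$. This is clear if $|a_i|=d$. Otherwise, the $i$-th leg is attached to a vertex of genus zero. By Proposition~\ref{prop:down}, we may split this vertex so that the leg is attached to a trivalent vertex adjacent to a link. Apply Lemma~\ref{lem:lcm} with $c=|a_i|$, and return to a general point of type $\Theta_0$ by Proposition~\ref{prop:up}. The claim again follows from maximality.

The least common multiple of the numbers $d/\gcd(a_i,d)$ is $d/\delta$, so $d/\delta$ divides $s'$. Our point maps to the generic point of $\Sigma_{s'}$, where the Jacobian is ordinary. By Lemma~\ref{lem:order} and \eqref{eq:order}, we get $r=s'\delta/d$. Thus $s'=s$.
\end{proof}

\subsection{The proof of the Main Theorem}
Let $r$ be a positive divisor of $\delta$, and set $s:=rd/\delta$. We have $s=1$ exactly when $r=1$ and $n=2$. In this case $Z_r$ is empty, since distinct points of a curve of positive genus are not linearly equivalent. Assume that $s\ge2$, and let $z$ be a general $k$-point of $\Sigma_s$. We work on an \'etale chart of $\CM^\ct_{g,n}$ at $z$.

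Let $V$ be the zero scheme of $r\sigma_{A/\delta}$. It is given by $g$ equations. On the boundary stratum through $z$, these equations say that the difference of the special points on each link is $s$-torsion. By (T1), they define a smooth subscheme of codimension $g$ in the stratum. Hence $V$ is smooth of codimension $g$ at $z$, and transverse to the stratum. In particular, it is not contained in the boundary.

Set $q:=(\delta/r)_p$. The Jacobian is ordinary at $z$, so over the completed local ring its formal group is $\widehat\GG_m^{\,g}$. The section $r\sigma_{A/\delta}$ is a point $(1+x_1,\dotsc,1+x_g)$ of this group. By the previous paragraph, the $x_i$ are part of a regular system of parameters. Since $\sigma_A=\frac\delta r\cdot r\sigma_{A/\delta}$, the zero scheme of $\sigma_A$ is given by the ideal
\[
(x_1^q,\dotsc,x_g^q).
\]
Thus exactly one component of $\DR_g(A)$ contains $z$ in its closure. This component has dimension $2g-3+n$ and multiplicity $q^g$. Its general curve is ordinary, and $\sigma_{A/\delta}$ has order $r$ at its generic point by Lemma~\ref{lem:order}. By Theorem~\ref{thm:degeneration}, it is the only component with generic order $r$.

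Finally, apply this conclusion to the sequence $A':=\frac r\delta A$. The locus $Z_r$ is open in $\DR_g(A')$, and the components meeting it are exactly those with generic order $r$. Hence $Z_r$ is irreducible. Its closure is the component found above, and the proof is complete. \qed

\section{Irreducibility of double Hurwitz schemes}\label{sec:hurwitz}
Let $\mu,\mu'$ be partitions of $d$, and $\delta$ the greatest common divisor of all their parts. Denote by $H_g(\mu,\mu')$ the moduli space of separable coverings $f\colon C\to\PP^1$ by smooth connected curves of genus $g\ge1$, with ramification profiles $\mu$ over $0$ and $\mu'$ over $\infty$. The parts may be divisible by $p$. The \emph{exponent} of $f$ is the largest $m$ such that $f$ is an $m$-th power in $k(C)$.

\begin{thm}\label{thm:hurwitz}
In any characteristic, the connected components of $H_g(\mu,\mu')$ are irreducible. They are classified by the exponent, which runs over the positive divisors $m\ne d$ of $\delta$ with $m_p=1$. If $p\ne2$, then the coverings that are simply branched away from $0$ and $\infty$ are dense, and so the same statements hold for their moduli space.
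\end{thm}

\begin{proof}
Set $A:=(\mu,-\mu')$. The pairs consisting of a pointed curve and a function $f$ with divisor $\sum a_ip_i$ form a $\GG_m$-torsor over $\DR_g(A)$. The function has exponent $m$ exactly when the curve belongs to $Z_{\delta/m}$, and it is separable exactly when $m_p=1$. By the Main Theorem, the coverings of exponent $m$ form a non-empty irreducible locus, unless $m=d$. These loci are open and closed in $H_g(\mu,\mu')$, because the prime-to-$p$ part of the order of a torsion section is locally constant.

Suppose that $p\ne2$, and let $f$ be a separable covering. It is \'etale outside finitely many points. By formal patching \cite{HS99}, arbitrary deformations of its formal germs at these points glue to a deformation of $f$. Keep the germs over $0$ and $\infty$ fixed. At every other ramification point, choose a local coordinate $u$ and deform the germ to
\[
f(u)+\alpha_0+\alpha_1u+\alpha_2u^2,
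\]
using independent parameters at different points. The critical locus has coordinates $u,\alpha_0,\alpha_2$, and $f''(u)+2\alpha_2$ does not vanish identically on it. Hence the generic critical points are simple. The critical value has differential $d\alpha_0+u\,d\alpha_1+u^2d\alpha_2$, so distinct critical points have distinct values. Thus the generic member of the deformation is simply branched away from $0$ and $\infty$.
\end{proof}

\section{Reduction modulo \texorpdfstring{$p$}{p}}\label{sec:reduction}
Assume that $p>0$. The loci $Z_r$ depend only on $r$ and on the primitive sequence $B:=A/\delta$, so we may consider them for all $r\ge1$. Let $Z_r^0$ be the corresponding locus over the fraction field of the ring of Witt vectors $W(k)$. Denote by $\mathrm{sp}[Z_r^0]$ the cycle of the special fiber of its closure in $\CM_{g,n}$ over $W(k)$.

\begin{thm}\label{thm:reduction}
If $p\nmid r$ and $j\ge0$, then
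\[
\mathrm{sp}[Z^0_{rp^j}]=[\overline Z_{rp^j}]+\sum_{i=0}^{j-1}p^{\,g(j-i-1)}(p^g-1)\,[\overline Z_{rp^i}].
\]
\end{thm}

\begin{proof}
Over $W(k)$, the locus $\DR_g(mB)$ is locally given by $g$ equations in a smooth stack. By the Main Theorem, its non-empty fibers have pure codimension $g$. Hence it is flat, and the cycle of its generic fiber specializes to the cycle of its special fiber. Applying the Main Theorem in both characteristics, we get
\[
\sum_{m'\mid m}\mathrm{sp}[Z^0_{m'}]=\sum_{m'\mid m}(m/m')_p^{\,g}\,[\overline Z_{m'}]
\]
for every $m\ge1$. The formula follows by M\"obius inversion.
\end{proof}

For $g=1$ and $n=2$, these are the classical multiplicities of the Igusa curves in the reduction of the modular curve $Y_1(rp^j)$; see \cite[\S13.5]{KM85}.

\end{document}
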